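\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,stmaryrd}
\usepackage[colorlinks]{hyperref}

\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mmax}{\mathcal{M}_{\max}}
\newcommand{\cube}{\mathcal{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\seg}[1]{\llbracket 0,#1-1\rrbracket}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\lab}{lab}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Measures of Maximal Entropy of Tilings]
{Characterisation of the Simplices of Measures of Maximal Entropy of Tilings}
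\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The measures of maximal entropy of a subshift of finite type form a Choquet simplex.
We determine which simplices occur in each dimension $d\geq 2$, jointly with the value of the entropy.
A pair $(h,K)$ is realised if and only if $h$ is upper semicomputable
and $K$ has a copy in the Hilbert cube which is effectively closed \emph{relative to the oracle $h$}.
The subshift can be taken transitive, and minimal when $h=0$.
We then show that the oracle cannot be removed from this statement.
Finally, we prove that uniqueness of the measure of maximal entropy is a $\Pi_3$-complete problem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A subshift of finite type (\emph{SFT}) consists of the colourings of $\Z^d$
that obey finitely many local rules.
Its entropy is the growth rate of its number of patterns,
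and its measures of maximal entropy describe what a typical colouring looks like.
These measures form a Choquet simplex,
whose extreme points play the role of the phases of the system.
When $d=1$ this simplex is finite-dimensional,
and it is a single point if the SFT is irreducible~\cite{Par64}.
Burton and Steif discovered that this fails for $d\geq2$~\cite{BS94}.
They obtained any finite number of phases, and a continuum of them for $d\geq3$~\cite{BS95}.

Without the finite type condition, the shape of a simplex of measures is unconstrained.
Downarowicz proved that each metrisable Choquet simplex is the set of invariant measures
of a minimal subshift~\cite{Dow91}, and Cortez did the same for tiling systems~\cite{Cor06}.
There are only countably many SFTs, so for them some obstruction must exist.
For the \emph{value} of the entropy, Hochman and Meyerovitch showed that the obstruction is algorithmic:
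the entropies of multidimensional SFTs are the non-negative upper semicomputable numbers~\cite{HM10}.
Gangloff and Sablik later realised all of them with transitive SFTs~\cite{GS21}.

Several results of the same kind concern measures.
Chazottes, Gambaudo, Hochman and Ugalde characterised the finite-dimensional convex sets
obtained by projecting the invariant measures of an SFT~\cite{CGHU12}.
Gayral, Sablik and Taati characterised the sets of zero-temperature limits
of uniformly chaotic finite-range models~\cite{GST23}.
Durand and Romashchenko built minimal SFTs that simulate any minimal effective subshift~\cite{DR21},
which yields a quotient of the simplex of invariant measures but does not identify the simplex itself.
The computability of individual measures has also been studied~\cite{BHLZ23,GHR11,KLW26}.
To our knowledge, the simplices of measures of maximal entropy of SFTs had not been characterised.

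We give such a characterisation here, for each value of the entropy.
Given an oracle $O$, call a simplex \emph{$O$-effective} if it is affinely homeomorphic
to a convex subset of the Hilbert cube that is effectively closed relative to $O$.
We write $\Mmax(X)$ for the set of measures of maximal entropy of $X$,
and $\simeq$ for affine homeomorphism.

\begin{theorem}[Characterisation]\label{thm:main}
Let $d\geq2$, let $h\geq0$ be a real number,
and let $K$ be a non-empty metrisable Choquet simplex.
The following are equivalent:
\begin{enumerate}
\item some effective $\Z^d$-subshift $X$ has entropy $h$ and $\Mmax(X)\simeq K$;
\item some transitive $\Z^d$-SFT $X$ has entropy $h$ and $\Mmax(X)\simeq K$,
and all the measures in $\Mmax(X)$ have full support;
\item $h$ is upper semicomputable and $K$ is $h$-effective.
\end{enumerate}
\end{theorem}

Forgetting $K$ gives back the theorem of Hochman and Meyerovitch.
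For $h=0$ the SFT is minimal, and we get a finite type version of Downarowicz's theorem.
The new phenomenon is the interaction between $h$ and $K$.
Local rules cannot compute the entropy, they can only refute guesses that are too large.
Maximising entropy discards the guesses that are too small.
Under a measure of maximal entropy, the machines embedded in a tiling
can therefore use the digits of a non-computable number.

This has visible consequences.
There is an SFT whose simplex of measures of maximal entropy
is not that of any SFT with computable entropy,
nor the simplex of invariant measures of any effective subshift.
A unique measure of maximal entropy can encode the halting problem.
Uniqueness itself is $\Pi_3$-complete, one level above unique ergodicity.

After fixing the vocabulary in Section~\ref{sec:setting},
we convert effective simplices into sequences of stochastic matrices in Section~\ref{sec:diagrams}.
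In Section~\ref{sec:tilings} we build minimal tilings
whose invariant measures follow such a sequence exactly.
In Section~\ref{sec:oracle} we use entropy to supply these tilings with an oracle.
Section~\ref{sec:characterisation} gives the matching upper bound and completes the proof of Theorem~\ref{thm:main}.
The decision problems are treated in Section~\ref{sec:hierarchy}.

\section{General Setting}\label{sec:setting}

This section collects the classical facts we rely on,
first from ergodic theory and convexity, then from computability.
Logarithms are in base $2$.

\subsection{Subshifts, Entropy and Simplices}

\begin{definition}[Subshifts]
Let $\A$ be a finite alphabet and $\F$ a set of finite patterns.
The \emph{subshift} $X_\F\subset\A^{\Z^d}$ is the set of configurations
that contain no translate of a pattern of $\F$.
It is an \emph{SFT} if $\F$ is finite, and \emph{effective} if $\F$ is computably enumerable.
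A non-empty subshift is \emph{transitive} if some orbit under translations is dense,
and \emph{minimal} if all orbits are.
\end{definition}

A \emph{tileset} is a finite set of unit squares with coloured sides.
Its tilings, in which adjacent sides have equal colours, form a $\Z^2$-SFT.

\begin{definition}[Measures of Maximal Entropy]
Let $X$ be a non-empty subshift, $B_n=\seg{n}^d$,
and $\mathcal{L}_n(X)$ the set of patterns on $B_n$ that occur in $X$.
Let $\M(X)$ be the set of translation-invariant probability measures on $X$, with the weak-* topology.
For $\mu\in\M(X)$, put $H_n(\mu)=-\sum_{w\in\A^{B_n}}\mu([w])\log\mu([w])$.
The entropies of $X$ and of $\mu$ are:
\[
h(X)=\inf_n \frac{\log|\mathcal{L}_n(X)|}{n^d},\qquad h(\mu)=\inf_n\frac{H_n(\mu)}{n^d},
\]
and both infima are limits. We set $\Mmax(X)=\{\mu\in\M(X),\,h(\mu)=h(X)\}$.
\end{definition}

The map $\mu\mapsto h(\mu)$ is affine and upper semicontinuous, with maximum $h(X)$~\cite{Kel98}.
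Hence $\Mmax(X)$ is a non-empty closed face of the Choquet simplex $\M(X)$.
It is thus a Choquet simplex, and its extreme points are the ergodic measures of maximal entropy.

From now on, \emph{simplex} means non-empty metrisable Choquet simplex.
Let $\Delta_m\subset\R^m$ be the set of probability vectors.
Affine maps $\Delta_{m'}\to\Delta_m$ are the $m\times m'$ matrices whose columns are probability vectors,
which we call \emph{stochastic}.

\begin{definition}[Diagram]
A \emph{diagram} is a sequence of stochastic matrices $D_n:\Delta_{m_{n+1}}\to\Delta_{m_n}$, with $n\geq0$.
Its \emph{limit} is the compact convex set:
\[
\varprojlim D=\Big\{(p_n)\in\prod_n\Delta_{m_n},\ \forall n,\ p_n=D_np_{n+1}\Big\}.
\]
\end{definition}

By a theorem of Lazar and Lindenstrauss~\cite{LL71},
each simplex is affinely homeomorphic to the limit of a diagram of surjective maps.

\subsection{Oracles and Effective Simplices}

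We refer to Soare~\cite{Soa87} for computability theory.
The halting problem is denoted $\emptyset'$.
A set of integers is $\Pi_k$ (resp.\ $\Sigma_k$) if it is defined by $k$ alternating quantifiers,
starting with $\forall$ (resp.\ $\exists$), in front of a decidable predicate.
Completeness refers to computable many-one reductions.
By Post's theorem, for $k\geq1$, being $\Pi_k$ relative to $\emptyset'$ is the same as being $\Pi_{k+1}$,
and likewise for $\Sigma_k$.

A real $h$ is \emph{upper semicomputable} if it is the infimum of a computable sequence of rationals.
As an oracle, $h$ stands for the set $\{q\in\Q,\,q<h\}$.

Let $\cube=[0,1]^{\N^*}$ be the Hilbert cube.
A \emph{box} is a subset of $\cube$ defined by finitely many strict rational bounds on coordinates.
A \emph{form} is a function $x\mapsto q_0+q_1x_1+\dots+q_nx_n$ with rational coefficients.
If $K\subset\cube$ is compact and convex,
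the forms are uniformly dense among the continuous affine functions on $K$~\cite[Chapter I.1]{Alf71}.

\begin{definition}[Effective Simplex]
A set $K\subset\cube$ is \emph{effectively closed relative to $O$}
if a machine with oracle $O$ enumerates boxes whose union is $\cube\setminus K$.
A simplex is \emph{$O$-effective} if it is affinely homeomorphic to such a convex set.
We omit $O$ when it is computable.
Effectively closed subsets of $\{0,1\}^{\N^*}$ are defined likewise, using cylinders.
\end{definition}

\begin{remark}[Effective Compactness]\label{rem:compact}
Let $K$ be effectively closed relative to $O$, and let $U$ be the union of a computable sequence of boxes.
The inclusion $K\subset U$ is semi-decidable with the oracle $O$, uniformly in the data.
Indeed, it holds exactly when finitely many of the boxes enumerated for $U$ and for $\cube\setminus K$ cover $\cube$.
The same is true in finite powers of $\cube$.
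\end{remark}

\section{Effective Simplices Have Computable Diagrams}\label{sec:diagrams}

A hierarchical tiling handles one finite matrix at each scale,
so we first need an algorithmic form of the Lazar--Lindenstrauss theorem.
We cannot compute points of $K$, only approach it from the outside.
We will thus factor neighbourhoods of $K$ through finite-dimensional simplices,
and conclude by an approximation argument for inverse limits in the manner of Brown~\cite{Bro60}.
The algebraic counterpart of this statement, for dimension groups,
is due to Eagle, Goldbring and McNicholl~\cite{EGM26}.

\begin{proposition}[Diagram of an Effective Simplex]\label{prop:diagram}
Let $K\subset\cube$ be a simplex which is effectively closed relative to $O$.
There is an $O$-computable diagram $D$, with dyadic entries and $m_0=1$, such that $\varprojlim D\simeq K$.
A machine for $D$ can be computed from a machine for $K$.

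\begin{proof}
By Remark~\ref{rem:compact}, we can enumerate with $O$ the forms $\ell_1,\ell_2,\dots$ that are positive on $K$.
The sets $C^{s}=\{x\in\cube,\ \ell_1(x),\dots,\ell_s(x)\geq0\}$ are compact convex neighbourhoods of $K$ in $\cube$.
By the Hahn--Banach theorem, they decrease to $K$.

We construct integers $0=s_0<s_1<\cdots$, sets $C_n=C^{s_n}$, and affine maps:
\begin{equation}\label{eq:tower}
\Delta_{m_0}\xleftarrow{\ f_0\ }C_0\xleftarrow{\ g_1\ }\Delta_{m_1}
\xleftarrow{\ f_1\ }C_1\xleftarrow{\ g_2\ }\Delta_{m_2}\xleftarrow{\ f_2\ }\cdots
\end{equation}
starting from $m_0=1$ and $C_0=\cube$.
The coordinates of $f_n$ will be forms with dyadic coefficients,
and $g_n$ will send vertices to finitely supported dyadic points.
Put $r_n=g_nf_n$ and $R_{k,n}=r_{k+1}\cdots r_n:C_n\to C_k$, with $R_{n,n}$ the identity.
At stage $n\geq1$, we search for $s_n,m_n,f_n,g_n$ such that
$f_n(C_n)\subset\Delta_{m_n}$, $g_n(\Delta_{m_n})\subset C_{n-1}$, and:
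\begin{equation}\label{eq:close}
\left|R_{k,n}(x)_i-R_{k,n-1}(x)_i\right|\leq2^{-n}
\quad\text{for all }x\in C_n,\ k<n,\ i\leq n.
\end{equation}
For a given candidate, these conditions are decided by linear programming.

Let us check that the search ends.
Condition~\eqref{eq:close} asks that $|\phi\circ g_nf_n-\phi|\leq2^{-n}$ on $C_n$,
for $\phi$ in a finite set of forms fixed by the earlier stages.
The Lazar--Lindenstrauss theorem provides a continuous affine surjection $f:K\to\Delta_m$
such that each $\phi$ varies by less than $2^{-n-1}$ on each fibre.
Lifting the vertices gives an affine section $g:\Delta_m\to K$,
and then $|\phi\circ gf-\phi|<2^{-n-1}$ on $K$.
Move $f$ slightly towards the barycentre of $\Delta_m$,
and approximate its coordinates by dyadic forms with sum $1$.
Approximate the images of the vertices under $g$ by finitely supported dyadic points of the neighbourhood $C_{n-1}$.
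The new maps satisfy $f>0$ and $|\phi\circ gf-\phi|<2^{-n}$ on $K$.
By compactness, these strict inequalities hold on $C^s$ for large $s$, as required.

The matrices $D_n=f_ng_{n+1}$ are stochastic and dyadic.
Reading every other term of~\eqref{eq:tower}, we see that $\varprojlim D$ is affinely homeomorphic to:
\[
K'=\Big\{(x^n)\in\prod_nC_n,\ \forall n\geq1,\ x^{n-1}=r_n(x^n)\Big\}.
\]
Define $\alpha:K\to K'$ by $\alpha(x)^k=\lim_nR_{k,n}(x)$,
and $\omega:K'\to K$ by $\omega((x^n))=\lim_nx^n$.
By~\eqref{eq:close}, used with $k=n-1$ for $\omega$, both limits exist uniformly in each coordinate.
The second one lies in $\bigcap C_n=K$. Both maps are thus affine and continuous.

Summing~\eqref{eq:close} gives $|\alpha(x)^k_i-x_i|\leq2^{-k}$ for $i\leq k$, so $\omega\alpha$ is the identity.
Conversely, let $(x^n)\in K'$ converge to $x$.
For $N\geq n\geq\max(k,i)$, we have $x^k=R_{k,N}(x^N)$, and $x^N$ belongs to $C_0,\dots,C_N$.
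Summing~\eqref{eq:close} again gives $|x^k_i-R_{k,n}(x^N)_i|\leq2^{-n}$.
Letting $N\to\infty$ and then $n\to\infty$, we obtain $x^k=\alpha(x)^k$.
\end{proof}
\end{proposition}

\section{Minimal Tilings with Prescribed Invariant Measures}\label{sec:tilings}

Sequences of substitutions can be enforced by local rules~\cite{AS14,CGPV26,DRS12,Moz89}.
We need more than a factor map onto the substitutive system,
since the auxiliary layers must not create any invariant measure.
We will use the fixed-point tilesets of Durand, Romashchenko and Shen~\cite{DRS12},
together with a variant of the slots by which Durand and Romashchenko make them minimal~\cite{DR21}.
The slots are arranged so that their effect on frequencies is known exactly.

\begin{definition}[Label System]
A \emph{label system} consists, for each $k\geq0$, of a non-empty set $\Lambda_k\subset\{0,1\}^{2k+2}$,
an involution $\iota$ of $\Lambda_k$, and a map
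\[
S_k:\Lambda_{k+1}\times\seg{2^{k+1}}\to\Lambda_k
\quad\text{such that}\quad S_k(\iota a,x)=\iota S_k(a,x).
\]
It comes with algorithms, clocked by a polynomial in $k$,
that test membership in $\Lambda_k$, output some element of $\Lambda_k$, and evaluate $\iota$ and $S_k$.
Its diagram $M$ is given by $M_k(a,a')=2^{-k-1}\#\{x,\ S_k(a',x)=a\}$.
\end{definition}

Let $\epsilon_k=2^{-k-10}$ and $\gamma=\prod_{k\geq0}(1-\epsilon_k)$.
The number $\gamma>0$ is computable, and does not depend on the label system.

\begin{theorem}[Realisation of a Label System]\label{thm:tiles}
From a label system, we can compute a tileset whose set of tilings $Y$ is minimal, has zero entropy,
and admits an affine homeomorphism $\Psi:\M(Y)\to\varprojlim M$.

Moreover, each tile has a label in $\Lambda_0$,
and there is an $\iota$-invariant probability vector $\eta$ on $\Lambda_0$ such that,
under any $\mu\in\M(Y)$, the label at the origin has law $\gamma\Psi(\mu)_0+(1-\gamma)\eta$.
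\end{theorem}

The rest of this section proves the theorem. Later sections only use its statement.

\subsection{The Plain Tiles}

A tileset $\tau$ \emph{simulates} $\tau'$ with zoom $N$ if there is an injection $\sigma$
from $\tau'$ to the valid $N\times N$ blocks of $\tau$, called \emph{macro-tiles},
such that two tiles match exactly when their images do,
and each $\tau$-tiling splits along a unique grid into macro-tiles.

The fixed-point construction~\cite[Sections 2, 3 and 5]{DRS12} produces tilesets $\tau_0,\tau_1,\dots$,
where $\tau_k$ simulates $\tau_{k+1}$ with zoom $N_k$.
Tiles carry coordinates modulo $N_k$.
The four colours of the simulated tile are written in binary in the middle of the sides of the macro-tile.
Wires bring them to a central computation zone,
where a fixed deterministic universal machine runs a program on these colours and on the level $k+1$, and must accept.
The program is the same at all levels.
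It decides membership in $\tau_{k+1}$, and reads its own text in order to do so.
Any further rule may be added to the tilesets, as long as the wires and the computation still fit.

We take $N_k=2^{c(k+1)}$, for a large even integer $c$ chosen below, and write $N=N_k$.
The computation zone has side $\sqrt N$.
The wires have length $O(N)$, and stay within distance $N/16$ of the two medians of the macro-tile.
A \emph{plain tile} of level $k$ has:
\begin{itemize}
\item a \emph{position} $p=(p_1,p_2)\in\seg{N}^2$;
\item a \emph{parent label} $a\in\Lambda_{k+1}$;
\item a \emph{state} in a fixed finite set, which describes the wires and the computation, and is blank elsewhere.
\end{itemize}
Each side shows its own coordinates modulo $N$.
A side on the border of the macro-tile also shows the bit of the wire that crosses it, if any.
Any other side also shows the parent label and the states of the two cells it separates.
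The input of the machine has one extra field,
and the tiles holding this field must copy the corresponding bits of their parent label.

The \emph{residue} of a position is $\rho(p)=\lfloor p_1/8\rfloor\bmod 2^{k+1}$.
The \emph{label} of a tile $t$ with position $p$ and parent label $a$ is:
\[
\lab(t)=S_k(a,\rho(p))\in\Lambda_k.
\]
A position is \emph{active} if it is within distance $1$ of the border, of a wire or of the computation zone.
At an inactive position, there is exactly one plain tile for each parent label.
Colours of level $k+1$ have $O(c(k+1))$ bits, so there are $O(c(k+1)N)$ active positions.

\begin{lemma}\label{lem:block}
A valid $2\times2$ block of plain tiles is determined by its eight outer colours.

\begin{proof}
The positions are read on the outer sides.
A cell with an outer side that is not on the border of a macro-tile shows its parent label and its state there.
Any other cell is a corner of a macro-tile which contains the whole block.
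Its state is then blank, and its parent label is that of its neighbours.
These data determine the four inner sides.
\end{proof}
\end{lemma}

\subsection{Adding the Slots}

What prevents minimality is that some patterns at active positions may be rare or absent in a given tiling.
We will display all of them in each macro-tile.

Call \emph{exhibit} a valid $2\times2$ block of plain tiles with at least one active position.
It may straddle the border of a macro-tile.
To a plain tile $t$ with position $p$ and parent label $a$, we associate a \emph{companion}.
This is a $2\times2$ block of plain tiles with parent label $\iota a$,
whose four positions have residue $\rho(p)$ and lie in $[N/8,N/4)\times\{3N/4,3N/4+1\}$.
We take the leftmost such block. Its four tiles have label $\iota\lab(t)$.

The \emph{gallery} is the rectangle of positions:
\[
[N/8,\,N/4)\times[N/8,\,N/8+2^{-k}N/8).
\]
It is far from the positions used by exhibits and companions.
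Cut it into $8\times8$ squares.
The central $2\times2$ part of each square is a \emph{slot}, and the twelve positions around it are its \emph{frame}.
The slots cover a proportion $\epsilon_k$ of all positions.
All residues are equally frequent among slot positions, hence also among the other positions.

We split the slots into $2^{-k-15}N^2$ groups of eight.
An exhibit is specified by the index of an active position, four parent labels and $O(1)$ further bits.
This makes $\log N+8k+O(\log(c(k+1)))$ bits, so for large $c$ there are more groups than codes.
Each group reads its own number as a code.
If this code describes no exhibit, it uses a default one,
with blank states and a parent label given by the label system.
The group assigns its exhibit to four of its slots,
and the companions of the four tiles of this exhibit to the other four.
In this way, each exhibit is assigned to some slot,
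and the distribution $\theta_k$ of the labels of all assigned tiles is $\iota$-invariant.

We obtain $\tau_k$ from the plain tiles of level $k$ by two changes.
We delete the tiles whose position is in a slot.
On each side of a frame tile that faces its slot, we replace the colour
by the corresponding outer colour of the block assigned to this slot.
Such a side is called a \emph{window}.
A tile has at most one window, so its position, parent label and label remain well defined.
The program accepts at level $k+1$ if the four colours form a tile of $\tau_{k+1}$
whose label equals the extra input field.

To do so, it decodes at most one exhibit and makes a bounded number of calls to the label system.
Its length is $O(\log c)$, and its running time on the universal machine is bounded by a known polynomial in $c(k+1)$.
Since $\sqrt{N_k}=2^{c(k+1)/2}$, we can compute a value of $c$
for which the wires, the computation and the codes fit at all levels. We fix this value.

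\begin{lemma}[Simulation Lemma]\label{lem:simulation}
The tileset $\tau_k$ simulates $\tau_{k+1}$ with zoom $N_k$.
In the macro-tile $\sigma_k(t)$, each slot contains its assigned block,
and each other cell $p$ contains a tile with position $p$ and parent label $\lab(t)$.
In particular, the tile in an inactive cell $p$ only depends on $p$ and $\lab(t)$.

\begin{proof}
Consider a $\tau_k$-tiling.
The colour of a side between two frame positions has its coordinates in the gallery,
so it is not the colour of a window.
The tile across such a side thus has the expected position,
and each frame tile belongs to a complete frame of twelve tiles.
Two different frames are disjoint, because the position of a tile tells where its frame lies.
The $2\times2$ interior of a frame contains no frame tile,
because a second frame could not leave this interior without meeting the first.

All windows face the interiors of frames.
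The cells outside these interiors form a connected set, along which the coordinates progress normally.
Up to a translation, each such cell $v$ thus carries a tile with position $v\bmod N$.
It follows that the interiors are exactly the slots of the grid $N\Z^2$.
They are filled with plain tiles, so they contain their assigned blocks by Lemma~\ref{lem:block}.

In each square of the grid, the cells outside the slots are connected, so they share one parent label $a$.
The gallery meets neither the wires nor the computation zone.
Hence the bits on the border form a tile $t\in\tau_{k+1}$ with $\lab(t)=a$.
As the machine is deterministic, $t$ determines the whole square, which we call $\sigma_k(t)$.
Conversely, each $t\in\tau_{k+1}$ gives a valid square in this way.
The border only shows coordinates and the colours of $t$, so matching is preserved in both directions.
\end{proof}
\end{lemma}

Let $Y$ be the set of $\tau_0$-tilings.
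A tile of $\tau_k$ expands to a valid block of $\tau_0$-tiles with side $L_k=N_0\cdots N_{k-1}$,
which we call a \emph{$k$-macro-tile}.
In particular $Y\neq\emptyset$, and each $y\in Y$ splits uniquely into $k$-macro-tiles for all $k$.

\begin{lemma}[Minimality]\label{lem:minimal}
Each label in the range of $S_k$ is the label of some $k$-macro-tile inside every $(k+1)$-macro-tile.
The SFT $Y$ is minimal and has zero entropy.

\begin{proof}
Along the bottom border, away from the wires, there are exhibits with any parent label and any residue.
This proves the first claim.

A finite pattern of $Y$ lies, for large $k$, in a $2\times2$ block $B$ of $k$-macro-tiles.
If one of the four sits in an active cell of its $(k+1)$-macro-tile,
then $B$ is an exhibit, and it occurs in every $(k+1)$-macro-tile.
Otherwise, $B$ lies in inactive cells of a single $(k+1)$-macro-tile.
By Lemma~\ref{lem:simulation}, it occurs in all $(k+1)$-macro-tiles with the same label,
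hence in every $(k+2)$-macro-tile by the first claim.
Each pattern of $Y$ thus occurs in each configuration of $Y$.

Finally, $|\mathcal{L}_{L_k}(Y)|\leq L_k^2|\tau_k|^4$ and $\log|\tau_k|=O(c(k+1))$, so $h(Y)=0$.
\end{proof}
\end{lemma}

\subsection{The Invariant Measures}

For $y\in Y$, let $T_k(y)\in\tau_k$ be the tile whose $k$-macro-tile covers the origin,
and $o_k(y)\in\seg{L_k}^2$ the location of the origin in it.
The level sets of $(T_k,o_k)$ are closed and partition $Y$, so these maps are continuous.
Write $o_{k+1}=L_kz_k+o_k$, so that $z_k$ is the cell occupied by $T_k$ in $\sigma_k(T_{k+1})$.
For $\mu\in\M(Y)$, let $\pi_k(\mu)$ be the law of $\lab(T_k)$.

\begin{lemma}[Labels Determine the Measure]\label{lem:measures}
The map $\mu\mapsto(\pi_k(\mu))_k$ is an affine homeomorphism from $\M(Y)$
onto the set of sequences of probability vectors such that:
\begin{equation}\label{eq:recursion}
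\forall k,\quad\pi_k=(1-\epsilon_k)M_k\pi_{k+1}+\epsilon_k\theta_k.
\end{equation}

\begin{proof}
Let $\mu\in\M(Y)$.
For a fixed $t$, the sets $\{T_{k+1}=t,\,o_{k+1}=v\}$ are translates of each other.
So $o_{k+1}$ is uniform and independent of $T_{k+1}$, and the same holds for $z_k$.
With probability $\epsilon_k$ the cell $z_k$ is in a slot, and then $\lab(T_k)$ has law $\theta_k$.
Otherwise $\lab(T_k)=S_k(\lab(T_{k+1}),\rho(z_k))$, with a uniform residue.
This gives~\eqref{eq:recursion}.
The map is affine and continuous, so by compactness it remains to prove that it is bijective.

Let $w$ be a pattern on a finite set $W$.
Let $E_k$ be the event that $z_k$ is inactive and $W$ lies in the $k$-macro-tile covering the origin.
It only depends on $o_{k+1}$, and its probability tends to $1$.
On $E_k$, by Lemma~\ref{lem:simulation}, the pattern seen on $W$ is a function of $(o_{k+1},\lab(T_{k+1}))$.
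The law of this pair is determined by $\pi_{k+1}(\mu)$.
Hence $\mu([w])=\lim_k\mu([w]\cap E_k)$ is determined by the sequence $(\pi_k(\mu))$, which proves injectivity.

Now let $(\pi_k)$ satisfy~\eqref{eq:recursion}, and fix $n$.
Each $a$ in the support of $\pi_n$ is in the range of $S_n$.
By Lemma~\ref{lem:minimal}, there is $y_a\in Y$ with $o_n(y_a)=0$ and $\lab(T_n(y_a))=a$.
Let $\mu_n$ be the law of $y_a$ shifted by $v$,
where $a$ has law $\pi_n$ and $v\in\seg{L_n}^2$ is uniform and independent of $a$.
Under $\mu_n$, the cell $z_k$ is uniform and independent of $T_{k+1}$ for each $k<n$.
By downward induction, $\lab(T_k)$ has law $\pi_k$ for all $k\leq n$.
Any accumulation point of $(\mu_n)$ is invariant, and is mapped to $(\pi_k)$.
\end{proof}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:tiles}]
It remains to subtract the contribution of the slots. Put:
\[
\gamma_k=\prod_{i\geq k}(1-\epsilon_i),\qquad
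\eta_k=\sum_{n\geq k}\epsilon_n\prod_{k\leq i<n}(1-\epsilon_i)\;M_k\cdots M_{n-1}\theta_n.
\]
The vector $\eta_k$ has mass $1-\gamma_k$, and the sequence $(\eta_k)$ satisfies~\eqref{eq:recursion}.
If probability vectors $\pi_k$ satisfy~\eqref{eq:recursion}, iterating this relation gives $\pi_k\geq\eta_k$.
So $\pi'_k=(\pi_k-\eta_k)/\gamma_k$ is a probability vector, and $\pi'_k=M_k\pi'_{k+1}$.
Conversely, each $\pi'\in\varprojlim M$ gives a solution $\gamma_k\pi'_k+\eta_k$ of~\eqref{eq:recursion}.
By Lemma~\ref{lem:measures}, $\Psi(\mu)=\pi'$ is the required affine homeomorphism.
The vector $\eta=\eta_0/(1-\gamma)$ is $\iota$-invariant,
because each $\theta_n$ is and the matrices $M_k$ commute with $\iota$.
\end{proof}

\section{Using the Entropy as an Oracle}\label{sec:oracle}

We now let the labels guess a binary sequence $u$, one digit per scale.
Following Hochman and Meyerovitch~\cite{HM10}, this sequence sets the density of some marked cells,
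which we turn into entropy.
We also give it a second role, as the oracle from which the diagram is computed.
A wrong guess may produce any diagram, but it will carry no measure of maximal entropy.

For $u\in\{0,1\}^{\N^*}$, write $\val(u)=\sum_{i\geq1}u_i2^{-i}$,
and let $\bar u$ be obtained by flipping all the digits.

\begin{definition}[Selector]
A \emph{selector} is an effectively closed set $P\subset\{0,1\}^{\N^*}$,
stable under $u\mapsto\bar u$ and containing $10^\infty$,
on which $\val$ reaches its maximum at a single point $u^*$.
\end{definition}

As $P$ contains both expansions of $\frac12$, we have $\val(u^*)>\frac12$, so $u^*$ begins with $1$.
The symmetry is there to make the contribution of the slots independent of $P$.

\subsection{Guessing the Oracle}

\begin{lemma}[Marked Tiles]\label{lem:marks}
Let $P$ be a selector and $K$ a $u^*$-effective simplex.
There is a tileset with some \emph{marked} tiles, whose set of tilings $Y$ is minimal and has zero entropy,
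with the following property.
The probability that the origin is marked has maximum
\[
\beta^*=\tfrac12+\gamma\left(\val(u^*)-\tfrac12\right)
\]
over $\M(Y)$, and the set of maximising measures is affinely homeomorphic to $K$.
The tileset can be computed from machines for $P$ and $K$.

\begin{proof}
Proposition~\ref{prop:diagram} gives a machine $\Phi$ which, with the oracle $u^*$,
computes a dyadic diagram $n\mapsto D_n$ with $m_0=1$ and limit $K$.
We first slow it down.
To each finite word $u$, we attach a counter $n(u)$ and a size $m(u)$, equal to $0$ and $1$ for the empty word.
Let $u$ have length $k+1$, and let $u^-$ be its prefix of length $k$.
Run $\Phi$ on the input $n(u^-)$ for $k$ steps,
using as an oracle whichever of $u$ and $\bar u$ begins with $1$.
Suppose that, without querying beyond this word, it outputs a stochastic matrix
with $m(u^-)$ rows, at most $k+1$ columns and entries in $2^{-k}\Z$.
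We then call this matrix $D(u)$, and set $n(u)=n(u^-)+1$.
Otherwise, $D(u)$ is the identity of size $m(u^-)$, and $n(u)=n(u^-)$.
In both cases, $m(u)$ is the number of columns of $D(u)$.
Along the prefixes of $u^*$, each $D_n$ is eventually accepted.
The resulting diagram is $D$ with identities inserted, so its limit is still $K$.

Fix an enumeration of words whose cylinders cover exactly the complement of $P$.
A word $u$ of length $k$ is \emph{alive} if no prefix of $u$ or $\bar u$ is enumerated within $k$ steps.
Prefixes of alive words are alive, and a sequence is in $P$ exactly when all its prefixes are alive.
Define:
\[
\Lambda_k=\left\{(u,j,b),\ u\in\{0,1\}^k\text{ alive},\ 1\leq j\leq m(u),\ b\in\{0,1\}\right\},
\]
and $\iota(u,j,b)=(\bar u,j,1-b)$.
As $m(u)\leq k+1$, these labels fit in $2k+2$ bits, and the prefix of $10^\infty$ provides one of them.
For $(u,j,b)\in\Lambda_{k+1}$ and $x=2x'+x''$, with $x'\in\seg{2^k}$ and $x''\in\{0,1\}$,
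we set $S_k((u,j,b),x)=(u^-,j',b')$, where:
\[
j'=\min\Big\{i,\ x'<2^k\sum_{l\leq i}D(u)_{lj}\Big\},\qquad
b'=\begin{cases}u_{k+1}&\text{if }x''=0,\\ b&\text{if }x''=1.\end{cases}
\]
Since $D(\bar u)=D(u)$, this commutes with $\iota$.
All of it is computable in time polynomial in $k$, so we have a label system.

Let $\pi\in\varprojlim M$.
The laws of the component $u$ are consistent, and define a probability measure $\nu$ on $P$.
The numbers $\beta_k=\pi_k(b=1)$ satisfy $\beta_k=\frac12\nu(u_{k+1}=1)+\frac12\beta_{k+1}$.
Therefore:
\[
\beta_0=\int\val\,\mathrm{d}\nu\leq\val(u^*),
\]
with equality exactly when $\nu=\delta_{u^*}$.

Let us describe this equality case, in which $u$ is fixed at all levels.
For a uniform $x$, the variables $x'$ and $x''$ are independent.
So $M_k$ acts on $(j,b)$ as the tensor product of $D(u^*_1\cdots u^*_{k+1})$ with a $2\times2$ matrix $G_k$.
As $n\to\infty$, both columns of $G_k\cdots G_n$ converge to the Bernoulli law with parameter $\sum_{i>k}2^{k-i}u^*_i$.
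Under $\pi_k$, the bit $b$ thus has this law and is independent of $j$.
The laws of $j$ form a point in the limit of the slowed-down diagram,
and each such point conversely defines a sequence $\pi$.
The maximisers of $\beta_0$ hence form a set affinely homeomorphic to $K$.

Apply Theorem~\ref{thm:tiles}, and mark the tiles whose label has $b=1$.
As $\eta$ is $\iota$-invariant, it gives mass $\frac12$ to this event.
The origin is thus marked with probability $\gamma\beta_0+\frac{1-\gamma}2$, and the lemma follows.
\end{proof}
\end{lemma}

\subsection{From Densities to Entropy}

\begin{lemma}[Free Symbols]\label{lem:free}
Let $Y$ be a minimal $\Z^d$-SFT with zero entropy, some of whose symbols are marked, and let $r\in\N^*$.
For $\nu\in\M(Y)$, let $\beta(\nu)$ be the probability that the origin is marked.
Let $X$ be the SFT obtained by writing a free symbol from $\{1,\dots,2^r\}$ on each marked cell.
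Then $h(X)=r\max\beta$, and the projection to $Y$ is an affine homeomorphism
from $\Mmax(X)$ onto the set of maximisers of $\beta$.
Moreover, $X$ is transitive and all the measures in $\Mmax(X)$ have full support.

\begin{proof}
Let $\lambda(\nu)$ be the lift of $\nu$ under which, given the first layer, the free symbols are independent and uniform.
Let $\mu\in\M(X)$ project to $\nu$.
The difference $J_n=H_n(\mu)-H_n(\nu)$ is the entropy of the free symbols in $B_n$, conditioned on the first layer in $B_n$.
Hence $J_n\leq r\beta(\nu)n^d$, with equality exactly when $\mu$ and $\lambda(\nu)$ agree on $B_n$.
Cutting $B_{mn}$ into copies of $B_n$ gives $J_{mn}\leq m^dJ_n$.
Since $h(\nu)=0$, we obtain $h(\mu)=\lim J_n/n^d=\inf J_n/n^d$.
So $h(\mu)\leq r\beta(\nu)$, with equality exactly when $\mu=\lambda(\nu)$.
This proves the first two claims.

As $Y$ is minimal, each $\nu$ has full support in $Y$, so each $\lambda(\nu)$ has full support in $X$.
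Under an ergodic measure of maximal entropy, almost every orbit is then dense.
\end{proof}
\end{lemma}

\begin{proposition}[Realisation with an Oracle]\label{prop:oracle}
Let $P$ be a selector, $K$ a $u^*$-effective simplex, $d\geq2$ and $r,m\in\N^*$.
There is a transitive $\Z^d$-SFT $X$, whose measures of maximal entropy have full support, such that:
\[
h(X)=\frac r{m^2}\left(\tfrac12+\gamma\left(\val(u^*)-\tfrac12\right)\right)
\quad\text{and}\quad\Mmax(X)\simeq K.
\]
It can be computed from $d,r,m$ and from machines for $P$ and $K$.

\begin{proof}
Start from the tileset of Lemma~\ref{lem:marks}.
Replace each tile by an $m\times m$ block, whose cells record this tile and their place in the block,
and only mark the lower left cell of the block of a marked tile.
Extend the configurations to $\Z^d$ by making them constant in the other $d-2$ directions.
These operations preserve minimality, zero entropy and the simplex of invariant measures,
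and they divide the density of marks by $m^2$.
We conclude with Lemma~\ref{lem:free}.
\end{proof}
\end{proposition}

\section{Upper Bound and Characterisation}\label{sec:characterisation}

We now check that no oracle stronger than the entropy is ever needed,
which will complete the proof of the main theorem.
We then show that the oracle does enlarge the class of simplices.

\subsection{Proof of the Characterisation}

By listing the patterns on the cubes $B_n$,
we identify an invariant measure $\mu$ with the point $(\mu([w]))_w$ of $\cube$.
This is an affine homeomorphism onto its image.

\begin{lemma}[Upper Bound]\label{lem:upper}
Let $X=X_\F$ be a non-empty effective subshift.
Then $h(X)$ is upper semicomputable, $\M(X)$ is effectively closed,
and $\Mmax(X)$ is effectively closed relative to $h(X)$.
It is also effectively closed relative to $\emptyset'$, uniformly in $\F$.

\begin{proof}
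The first claim is as in~\cite{HM10}.
By compactness, the patterns that do not occur in $X$ can be enumerated,
so $|\mathcal{L}_n(X)|$ and then $h(X)$ are upper semicomputable, uniformly in $\F$.

The set $\M(X)$ is defined in $\cube$ by an enumerable family of rational linear equations.
They express the total mass, the consistency and invariance of the marginals, and the vanishing on forbidden patterns.
A measure $\mu\in\M(X)$ is outside $\Mmax(X)$ exactly when $H_n(\mu)<qn^d$ for some $n$ and some rational $q<h(X)$.
As $H_n$ is a computable continuous function of finitely many coordinates,
each such condition defines a computable union of boxes.
So an enumeration of $\{q\in\Q,\,q<h(X)\}$ is all we need.
If $h(X)=\inf_ih_i$ with $(h_i)$ computable, then $q<h(X)$ means $\exists q'>q,\forall i,h_i\geq q'$.
This can be enumerated with $\emptyset'$, uniformly.
\end{proof}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
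The implication $(2\Rightarrow1)$ is clear, and $(1\Rightarrow3)$ is Lemma~\ref{lem:upper}.
Assume (3).

If $h=0$, then $K$ is effective.
Take a computable diagram for $K$, and slow it down as in Lemma~\ref{lem:marks}, with no oracle.
Keeping only the component $j$, with $\iota$ the identity, gives a label system whose diagram has limit $K$.
Theorem~\ref{thm:tiles} yields a minimal SFT with zero entropy and simplex of invariant measures $K$.
We extend it to $\Z^d$ as above.
All its invariant measures have maximal entropy and full support.

If $h>0$, choose $r,m\in\N^*$ such that:
\[
s:=\frac1\gamma\left(\frac{m^2h}r-\frac12\right)\in\left(0,\frac12\right).
\]
As $\gamma$ is computable, $s$ is upper semicomputable.
Let $u^*$ be a binary expansion of $\frac12+s$.
If this number is not dyadic, then $P=\{u,\ |\val(u)-\frac12|\leq s\}$ is a selector with maximiser $u^*$.
If it is dyadic, we take instead $P=\{u^*,\overline{u^*},10^\infty,01^\infty\}$.
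In both cases $u^*$ computes $h$, so $K$ is $u^*$-effective, and Proposition~\ref{prop:oracle} gives (2).
\end{proof}

\begin{corollary}\label{cor:classes}
Let $d\geq2$.
The simplices of invariant measures of $\Z^d$-SFTs are exactly the effective simplices,
and each of them is realised by a minimal SFT.
The simplices of measures of maximal entropy of $\Z^d$-SFTs are exactly the $\emptyset'$-effective simplices.

\begin{proof}
The upper bounds are in Lemma~\ref{lem:upper}.
For the converses, use the case $h=0$ above,
and then Theorem~\ref{thm:main} with an upper semicomputable $h$ that computes $\emptyset'$,
such as $\sum_{e\notin\emptyset'}4^{-e}$.
\end{proof}
\end{corollary}

\subsection{The Oracle Cannot be Removed}

The invariant measure of a uniquely ergodic effective subshift is computable~\cite{GHR11}.
For a unique measure of maximal entropy, the right bound is the entropy.

\begin{corollary}[Degree of a Unique Measure]
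If an SFT $X$ has a unique measure of maximal entropy, this measure is computable from $h(X)$.
For each upper semicomputable $h>0$ and each $d\geq2$, there is a transitive $\Z^d$-SFT with entropy $h$
and a unique measure of maximal entropy, from which $h$ can be computed.

\begin{proof}
By Remark~\ref{rem:compact}, if a singleton is effectively closed relative to $h(X)$,
its point is computable from $h(X)$.
In the SFT built above for a one-point simplex, the origin is marked with probability $h/r$.
\end{proof}
\end{corollary}

This says nothing yet about the \emph{shape} of the simplex, as a point is always effective.
To separate the two classes of Corollary~\ref{cor:classes},
we use two known results, whose proofs relativise to any oracle.
\begin{itemize}
\item Feiner~\cite{Fei70} constructed a computably enumerable Boolean algebra with no computable copy.
By Stone duality, there is an effectively closed $Z\subset\{0,1\}^{\N^*}$
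whose algebra of clopen sets has no computable copy.
\item Let $Z$ be a closed subset of $\{0,1\}^{\N^*}$.
Bazhenov, Harrison-Trainor and Melnikov~\cite{BHM23} proved that
if the Banach space $C(Z,\R)$ has a computable presentation, then $Z$ is computably metrisable.
Its algebra of clopen sets then has a computable copy~\cite{HMN20}.
\end{itemize}
Here a computable presentation is a dense sequence with respect to which
the norm and the linear operations are computable.

\begin{theorem}[A Non-Effective Simplex of Phases]
For each $d\geq2$, there is a transitive $\Z^d$-SFT $X$ such that $\Mmax(X)$ is not an effective simplex.
In particular, $\Mmax(X)\not\simeq\M(X')$ for every effective subshift $X'$,
and $\Mmax(X)\not\simeq\Mmax(X')$ if moreover $h(X')$ is computable.

\begin{proof}
By Feiner's theorem relative to $\emptyset'$, there is a set $Z$, effectively closed relative to $\emptyset'$,
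whose algebra of clopen sets has no $\emptyset'$-computable copy.
Let $K$ be the simplex of all probability measures on $Z$.
Using the masses of cylinders as coordinates, we see that $K$ is $\emptyset'$-effective.
As in Corollary~\ref{cor:classes}, $K\simeq\Mmax(X)$ for some transitive SFT $X$.

Suppose that $K\simeq K'$, with $K'\subset\cube$ effectively closed.
The space of continuous affine functions on $K'$ is then isometric to $C(Z,\R)$.
The forms are dense in it, and the linear operations on them are computable.
By Remark~\ref{rem:compact}, the norm $\max_{K'}|\ell|$ of a form is upper semicomputable, uniformly in $\ell$,
hence computable from $\emptyset'$.
So $C(Z,\R)$ has a $\emptyset'$-computable presentation.
By the second result relative to $\emptyset'$, this contradicts the choice of $Z$.
The last sentence of the theorem follows from Lemma~\ref{lem:upper}.
\end{proof}
\end{theorem}

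\begin{remark}
Strongly irreducible SFTs have computable entropy~\cite{HM10}.
The simplex above is therefore not realised by any of them,
and transitivity cannot be replaced by strong irreducibility in Theorem~\ref{thm:main},
even if we give up control of $h$.
Our examples have a periodic factor, and we do not address topologically mixing SFTs.
\end{remark}

\section{\texorpdfstring{$\Pi_3$}{Pi3}-Completeness of Uniqueness}\label{sec:hierarchy}

Our constructions are uniform, so they also provide reductions between decision problems.
Fix $d\geq2$.
Let $P_{uniq}$ be the set of finite families $\F$ such that $X_\F$ is non-empty
and has a unique measure of maximal entropy.
Let $P_{fin}$ be the set of those for which $X_\F$ is non-empty
and has finitely many ergodic measures of maximal entropy.

\begin{theorem}[Counting the Phases]
The problem $P_{uniq}$ is $\Pi_3$-complete, and $P_{fin}$ is $\Sigma_4$-complete.
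Hardness holds already for a family of transitive SFTs which all have the same entropy.

\begin{proof}
We begin with hardness.
Let $P_1$ be the set of sequences such that $u_1=1$, and $u_{e+2}=0$ for each $e\in\emptyset'$.
It is effectively closed, and it has a largest element $u^*$ for the coordinatewise order.
This element computes $\emptyset'$ and satisfies $\val(u^*)>\frac12$.
The union of $P_1$ and of its image under $u\mapsto\bar u$ is thus a selector with maximiser $u^*$.

Let $W_e\subset\N^*$ be the set enumerated by the $e$-th machine with oracle $\emptyset'$, and:
\[
K_e=\Big\{x\in\cube,\ \sum_ix_i\leq1\text{ and }x_i=0\text{ for all }i\in W_e\Big\}.
\]
This is the simplex of probability measures on a closed subset of $\N^*\cup\{\infty\}$,
and it has $1+|\N^*\setminus W_e|$ extreme points.
It is effectively closed relative to $u^*$, uniformly in $e$.
Proposition~\ref{prop:oracle}, with $r=m=1$, computes from $e$ a transitive SFT with $\Mmax\simeq K_e$,
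whose entropy does not depend on $e$.
This SFT is in $P_{uniq}$ exactly when $W_e=\N^*$, and in $P_{fin}$ exactly when $W_e$ is cofinite.
Relative to $\emptyset'$, these two conditions are $\Pi_2$-complete and $\Sigma_3$-complete~\cite[Chapter IV]{Soa87}.
They are thus $\Pi_3$-complete and $\Sigma_4$-complete.

For the upper bounds, recall that $X_\F\neq\emptyset$ is a $\Pi_1$ condition, and let $K=\Mmax(X_\F)$.
The extreme points of a simplex are affinely independent.
So $K$ has at most $k$ of them exactly when it contains no $k+1$ affinely independent points.
This means that for all indices $i_1,\dots,i_k$ and all rationals $\delta>0$:
\[
K^{k+1}\subset\left\{(x^0,\dots,x^k),\
\left|\det\left(x^a_{i_b}-x^0_{i_b}\right)_{1\leq a,b\leq k}\right|<\delta\right\}.
\]
By Lemma~\ref{lem:upper} and Remark~\ref{rem:compact},
this inclusion is semi-decidable with $\emptyset'$, uniformly in all parameters.
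Having at most $k$ ergodic measures of maximal entropy is hence $\Pi_3$, uniformly in $k$.
Taking $k=1$ gives $P_{uniq}\in\Pi_3$, and quantifying over $k$ gives $P_{fin}\in\Sigma_4$.
\end{proof}
\end{theorem}

\begin{remark}
The same proof with no oracle, using $\M(X_\F)$ and the case $h=0$ of the construction,
shows that unique ergodicity is $\Pi_2$-complete, with hardness among minimal SFTs.
The extra quantifier in $P_{uniq}$ is the one needed to know the entropy.
\end{remark}

\end{document}
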